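# On the derived McKay correspondence for groups of odd order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the derived McKay correspondence, in every dimension and for every projective crepant resolution, for groups of odd order which are nilpotent or whose centre is a 3-group. For an arbitrary group of odd order, we prove it after dividing both sides by an explicit elementary abelian 3-group. The proof combines wall-crossing on the given resolution with a gluing of local equivalences around a coordinate triangle.

## 1. Introduction

Let $V=\mathbb C^n$, let $G\subset SL(V)$ be a finite subgroup, and let $Y\to V/G$ be a projective crepant resolution. Write $D(-)$ for the bounded derived category of coherent sheaves. The derived McKay conjecture [Re] predicts an equivalence
$$D(Y)\simeq D([V/G]).\tag{1.1}$$

This is known for $n\le3$ [KV, BKR, Br], for symplectic groups [BK], and for abelian groups [Ka]. Ishii and Ueda [IU] proved a semiorthogonal version for subgroups of $GL_2(\mathbb C)$ by first resolving the quotient by a normal subgroup. In higher dimensions, that procedure reaches only resolutions which are themselves constructed in stages.

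We treat arbitrary projective crepant resolutions for a class of non-abelian groups.

**Theorem 1.1.** *Suppose that $G$ has odd order, or more generally has an abelian normal subgroup of odd index. Then (1.1) holds for every projective crepant resolution in each of the following cases:*

- *(a) $G$ is nilpotent;*
- *(b) the centre of $G$ is a 3-group, possibly trivial;*
- *(c) $n\le5$.*

In particular, the conjecture holds for all $p$-groups with $p$ odd. The usual methods do not apply directly, because

- $Y$ is not assumed to be a moduli space, and its fibres may have large dimension, and
- $Y$ is not assumed to come from a toric model, and flops between resolutions may pass through singular varieties.

Put $\omega=e^{2\pi i/3}$. Given a decomposition $V=V_1\oplus V'$ of representations with $\dim V_1=3$, call $V_1$ *trihedral* if $G$ acts on it, in some basis, by monomial matrices with even underlying permutations. Call it *centred* if moreover
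$$z_1:=\omega\,\mathrm{id}_{V_1}\oplus\mathrm{id}_{V'}\in G.$$

**Proposition 1.2.** *If $G$ has an abelian normal subgroup of odd index and $V/G$ has a crepant resolution, then every irreducible summand of $V$ is one-dimensional or trihedral.*

In this situation, let $V_1,\dots,V_r$ be the three-dimensional irreducible summands which are not centred. Let $Z_0$ be the group of central elements of $G$ acting trivially on all the other summands. Theorem 1.1 follows from the first part of the next result.

**Theorem 1.3.** *Let $G$ have an abelian normal subgroup of odd index, and let $Y\to V/G$ be a projective crepant resolution.*

1. *If $Z_0=1$, then $D(Y)\simeq D([V/G])$.*
2. *In general, put $E=\langle z_2,\dots,z_r\rangle$. Then*
$$D([Y/E])\simeq D([V/(G\times E)]).$$

We do not prove the full conjecture. Among groups of odd order, we do not prove (1.1) when $Z_0\ne1$; see Remark 7.2.

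The main step is a reduction theorem valid for any finite group.

**Theorem 1.4.** *Let $G\subset SL(V)$ be finite, and suppose that $V=V_1\oplus\dots\oplus V_k\oplus W$, where each $V_i$ is one-dimensional or centred trihedral. Let $K$ be a normal subgroup of $G$ and $M\to V/K$ a $G$-equivariant projective crepant resolution. Let $K_W\subset K$ be the subgroup acting trivially on all the $V_i$. Then there is a $G$-equivariant projective crepant resolution $M_W\to W/K_W$ with*
$$D([M/(G/K)])\simeq D([V_1\times\dots\times V_k\times M_W/(G/K_W)]).$$

The proof of Theorem 1.3 has four steps.

1. Dilation of a summand acts on any projective crepant resolution. Adding one coordinate turns this action into a Calabi–Yau variation of GIT quotients.
2. For a one-dimensional summand, the resulting equivalence removes every exceptional divisor involving that summand.
3. For a centred trihedral summand, it moves the problem to a family over $\mathbb P^2$. We apply Step 2 twice at each vertex of the coordinate triangle, in cyclic order, and glue the results.
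4. The structure of the group reduces what remains to a product of threefolds.

Step 1 uses grade restriction windows, which originate in work of Herbst, Hori and Page and were developed in [Se, HL, BFK]. The extra coordinate is the device familiar from the Landau–Ginzburg/Calabi–Yau correspondence. Step 4 uses the equivariant argument of [IU, Theorem 4.1]. Linear groups generated by elements of small age are studied much more generally in [GT]; we give a direct proof of the case we need.

Sections 2 and 3 contain the preliminaries and Step 1. Steps 2 and 3 occupy Sections 4 and 5. Proposition 1.2 is proved in Section 6, and Theorems 1.1 and 1.3 in Section 7.

## 2. Crepant resolutions and subgroups

A linear map $g$ of finite order with eigenvalues $e^{2\pi ia_j}$, $0\le a_j<1$, has *age* $\sum a_j$. It is *junior* if its age is one. Let $v_g$ be the monomial valuation giving weight $a_j$ to the corresponding eigencoordinate.

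We use two facts about a finite group $K\subset SL(V)$.

- The crepant exceptional divisors over $V/K$ correspond to the junior conjugacy classes of $K$. The divisor $E_g$ has valuation $v_g$ [IR].
- If $V/K$ has a crepant resolution, then $K$ is generated by junior elements [Y1, Theorem 1.1].

Call a pair $(K,M)$ as in Theorem 1.4 a *model*, and call $[M/(G/K)]$ its stack. Fix a model. Since $V/K$ is $\mathbb Q$-factorial, there is a relatively ample exceptional divisor $-\sum c(g)E_g$ on $M$. By averaging, we may take $c$ to be $G$-invariant. For a subgroup $L\subset K$, put
$$R_L=\bigoplus_{m\ge0}\{f\in\mathbb C[V]^L: v_g(f)\ge mc(g)\text{ for all junior }g\in L\},$$
$$M_L=\operatorname{Proj}R_L,\qquad U_L=\{v\in V:K_v\subset L\}.$$
Then $M_K=M$, the set $U_L$ is open, and $U_L/L\to V/K$ is étale. The normalizer of $L$ in $G$ acts on $R_L$. So does the group $C_L$ generated by translations along $V^L$ and linear maps commuting with $L$.

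**Lemma 2.1.** *Over $U_L/L$, the scheme $M_L$ is the pull-back of $M$. Consequently it is a projective crepant resolution over $(C_L\cdot U_L)/L$.*

*Proof.* The pull-back of $M$ is a crepant resolution of $U_L/L$. Its exceptional divisors are therefore given by the $v_g$ with $g\in L$ junior and $V^g\cap U_L\ne\emptyset$. The divisor of $v_g$ maps étale to $E_g$, so it has coefficient $-c(g)$ in the pulled-back ample divisor. The section algebra of that divisor is thus the restriction of $R_L$. The second assertion follows by applying $C_L$. ∎

If $L$ is normal in $G$, then $K/L$ acts freely on $U_L/L$. Hence
$$M=M_L/(K/L)\quad\text{over }U_L/K,\text{ with a free action.}\tag{2.1}$$
In particular, $[M_L/(G/L)]$ and $[M/(G/K)]$ agree over $U_L/G$.

**Corollary 2.2.**

1. *For every $v\in V$, the scheme $M_{K_v}$ is a projective crepant resolution of $V/K_v$. Hence $K_v$ is generated by junior elements.*
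2. *Let $V=V_1\oplus V'$ as a representation of $G$. Let $H$ and $K'$ be the subgroups of $K$ acting trivially on $V'$ and on $V_1$ respectively. Then*
$$M_H=M_1\times V',\qquad M_{K'}=V_1\times M',\qquad M_{H\times K'}=M_1\times M'$$
*for $G$-equivariant projective crepant resolutions $M_1\to V_1/H$ and $M'\to V'/K'$.*

*Proof.* For $L=K_v$, the open set $U_L$ contains $v$. Any point can be moved into it by translating along $V^L$ and contracting the complementary representation. This proves (1).

The groups $H$ and $K'$ are the stabilizers of general points of $V'$ and $V_1$, which gives the first two identities in (2). A junior element of $H\times K'$ lies in one factor. So $R_{H\times K'}$ is the Segre product of the algebras defining $M_1$ and $M'$, which gives the third. ∎

We call $(K',V_1\times M')$ the *slice* of $(K,M)$ along $V_1$. It is again a model.

## 3. Wall-crossing and gluing

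Derived categories carry their standard enhancements. All stacks below are quotients of smooth quasi-projective varieties by reductive groups.

Let a reductive group $\Gamma$ act linearizably on a smooth variety $N$, with an equivariant projective morphism $\pi:N\to\operatorname{Spec}R$. Let $\lambda$ be a central cocharacter of $\Gamma$, and $\chi$ a character with $a=\langle\chi,\lambda\rangle>0$. Assume that

- $\lim_{t\to0}\lambda(t)x$ exists for every $x\in\operatorname{Spec}R$, and
- the $\lambda$-weights on the tangent space at every fixed point of $N$ sum to $a$.

Let $N^\circ$ be the complement of $\pi^{-1}((\operatorname{Spec}R)^\lambda)$, and let $\Gamma$ act on $\mathbb A^1=\operatorname{Spec}\mathbb C[p]$ by $\chi^{-1}$. The stack $[N\times\mathbb A^1/\Gamma]$ lies over $B=\operatorname{Spec}R[p]^\Gamma$ and has open substacks
$$\mathcal N_+=[N\times\mathbb G_m/\Gamma]=[N/\ker\chi],\qquad \mathcal N_-=[N^\circ\times\mathbb A^1/\Gamma].$$

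**Proposition 3.1.** *There is a canonical $B$-linear equivalence $\Psi_\lambda:D(\mathcal N_+)\to D(\mathcal N_-)$. For $f\in\mathcal O(B)$, its restriction over $\{f\neq0\}$ is*

1. *the identity, if the preimage of $\{f\ne0\}$ lies in $\mathcal N_+\cap\mathcal N_-$;*
2. *the equivalence associated with $N_f$, if $f\in R^\Gamma$.*

*Proof.* The $\lambda$-fixed locus in $N\times\mathbb A^1$ is $N^\lambda\times0$. The attracting sets of its components cover $N\times0$, and the repelling sets cover $(N\setminus N^\circ)\times\mathbb A^1$.

Group the fixed components into $\Gamma$-orbits $F$, and order them by the weights of an ample linearization. Since $\lambda$ is central, this gives KN stratifications [HL, Definition 2.2] of the complements of $\mathcal N_+$ and $\mathcal N_-$, with cocharacters $\lambda$ and $\lambda^{-1}$ respectively.

We apply [HL, Lemma 2.9 and Theorem 2.10], which say the following for a KN stratification of a smooth quotient stack. Let $\eta_F$ be the weight on $F$ of the determinant of the conormal bundle of its stratum, and choose integers $w_F$. Then the complexes whose derived restriction to each $F$ has weights in $[w_F,w_F+\eta_F)$ form a subcategory which restricts equivalently to the complement of the strata.

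The tangent weights on $N\times\mathbb A^1$ sum to zero, so both stratifications have the same numbers $\eta_F$. Take $w_F=0$ for $\lambda$ and $w_F=1-\eta_F$ for $\lambda^{-1}$. The two subcategories then coincide, and the two restriction functors define $\Psi_\lambda$.

The weight condition is preserved by tensoring with perfect complexes from $B$ and by restriction to open subsets. This gives linearity, (1) and (2). ∎

In our applications, $N$ is a crepant resolution of an open subset of some $V/L$, possibly multiplied by an affine space, and $\lambda$ dilates an $a$-dimensional summand. The volume form of $V$ gives a nowhere vanishing form of weight $a$, so the assumption on tangent weights holds.

To glue such equivalences, let $\mathcal Y,\mathcal Y'$ be smooth irreducible separated Deligne–Mumford stacks over a variety $B$. Suppose both are isomorphic to $B$ over a dense open subset $B^\circ$. For $U\to B$ étale, a *normalized equivalence over $U$* is a $U$-linear equivalence $D(\mathcal Y_U)\to D(\mathcal Y'_U)$ together with an identification with the identity over $U^\circ=U\times_BB^\circ$.

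**Lemma 3.2.** *Isomorphism classes of normalized equivalences form a sheaf of sets on the étale site of $B$.*

*Proof.* By [BFN, Theorem 1.2], linear functors are given by kernels on the derived fibre product, compatibly with base change. By descent, normalized equivalences form a sheaf of spaces. It remains to show that these spaces are discrete.

The loop space at any point consists of the automorphisms of the identity functor of $D(\mathcal Y_U)$ trivialized over $U^\circ$. The kernel of that functor is $\Delta_*\mathcal O$. It is a sheaf because the diagonal is finite, so it has no negative self-extensions. It also has no nonzero local sections supported over $U\setminus U^\circ$. Hence an automorphism which is the identity over $U^\circ$ is the identity, and the loop space is contractible. ∎

## 4. Lines and threefold factors

**Proposition 4.1.** *Let $V=V_1\oplus V'$ with $\dim V_1=1$. The stack of any model is derived equivalent to the stack of its slice along $V_1$.*

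*Proof.* Apply Proposition 3.1 to $M$ with $\Gamma=G/K\times\mathbb G_m$, where $\mathbb G_m$ dilates $V_1$ and $\chi$ is the second projection. Let $x$ be the coordinate on $V_1$. Since $\{x\ne0\}\subset U_{K'}$, equation (2.1) gives
$$\mathcal N_-=[\mathbb G_m\times M'\times\mathbb A^1/(G/K'\times\mathbb G_m)].$$
The map $(x,m,p)\mapsto(xp,m)$ identifies this stack with $[V_1\times M'/(G/K')]$. ∎

For a finite group $H\subset SL_3(\mathbb C)$ and a generic stability parameter $\theta$, the moduli space $\mathcal M_\theta$ of $H$-constellations is a projective crepant resolution of $\mathbb C^3/H$. Its universal family induces an equivalence $D(\mathcal M_\theta)\simeq D([\mathbb C^3/H])$ [BKR, CI]. Every projective crepant resolution of $\mathbb C^3/H$ is of this form [Y2, Theorem 1.1].

**Lemma 4.2.** *Let $V=V_1\oplus V'$ with $\dim V_1=3$. Let $H\subset SL(V_1)$ and $K'\subset SL(V')$ be normal subgroups of $G$, and let $M'\to V'/K'$ be a $G$-equivariant projective crepant resolution. If $\theta$ is generic and $G$-invariant, then*
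$$D([\mathcal M_\theta\times M'/(G/(H\times K'))])\simeq D([V_1\times M'/(G/K')]).$$
*In particular, this holds for $\mathcal M_\theta=H\text{-Hilb}(V_1)$.*

*Proof.* Normalize the universal family by trivializing its $H$-invariant line bundle. It then has no nontrivial automorphisms. Since $\theta$ is $G$-invariant, transport of structure makes the family $G$-equivariant, extending its $H$-structure, with $K'$ acting trivially.

The equivalence $D(\mathcal M_\theta\times M')\simeq D([V_1/H]\times M')$ obtained by base change is therefore $G/(H\times K')$-equivariant. Passing to equivariant objects proves the lemma, as in [IU, Theorem 4.1]. For the Hilbert scheme, take $\theta(\rho)=1$ for every nontrivial irreducible representation $\rho$. ∎

## 5. Trihedral summands

**Proposition 5.1.** *Let $V=V_1\oplus V'$ with $V_1$ centred trihedral. The stack of any model is derived equivalent to the stack of its slice along $V_1$.*

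*Proof.* Let $x_1,x_2,x_3$ be the monomial coordinates on $V_1$, indexed modulo 3, and put $s=x_1x_2x_3$. Let $\mathcal Y$ be the stack of the given model $(K,M)$. With the notation of Corollary 2.2, let $\mathcal Y'$ be the stack of the model
$$(H\times K',\ H\text{-Hilb}(V_1)\times M').$$
Both models have slice $(K',V_1\times M')$. By Lemma 4.2, it suffices to prove $D(\mathcal Y)\simeq D(\mathcal Y')$.

**Step 1. The two stacks agree over $\{s\ne0\}$.**

Suppose that $s(v)\ne0$ and that $g\in K_v$ is junior. If $g$ is diagonal on $V_1$, it is trivial there, so $g\in K'$. Otherwise its eigenvalues on $V_1$ are $1,\omega,\omega^2$. These already contribute age one, so $g\in H$.

By Corollary 2.2(1), we get $K_v\subset H\times K'$. Thus (2.1) identifies $\mathcal Y$ over $\{s\ne0\}$ with the stack of $(H\times K',M_1\times M')$.

On $\{s\ne0\}\subset V_1$, every nontrivial stabilizer in $H$ is generated by an element with eigenvalues $1,\omega,\omega^2$. By Lemma 2.1 and Corollary 2.2, any projective crepant resolution is there étale locally the product of a line and the minimal resolution of an $A_2$-singularity. So $M_1$ agrees with $H\text{-Hilb}(V_1)$ on this set.

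**Step 2. Passage to $\mathbb P(V_1)$.**

For a subgroup $G_*\subset G$ containing $z_1$ and a normal subgroup $K_*$ of $G_*$, put
$$\Gamma(G_*,K_*)=(G_*/K_*\times\mathbb G_m)/\langle(z_1,\omega^{-1})\rangle,\qquad \chi(g,t)=t^3,$$
where $\mathbb G_m$ dilates $V_1$. The kernel of $\chi$ is $G_*/K_*$. Proposition 3.1 with $a=3$ gives
$$D(\mathcal Y)\simeq D(\widetilde{\mathcal Y}),\qquad \widetilde{\mathcal Y}=[M^\circ\times\mathbb A^1/\Gamma(G,K)],$$
and likewise $D(\mathcal Y')\simeq D(\widetilde{\mathcal Y}')$. The new stacks are smooth separated Deligne–Mumford stacks, birational over
$$\widetilde X=\big((V_1\setminus0)\times V'\times\mathbb A^1\big)/(G\times\mathbb G_m).$$
They agree over $\{s\ne0\}$ by Step 1. We extend this identification to a normalized equivalence over $\widetilde X$.

**Step 3. Equivalences on the coordinate charts.**

Let $G_1\subset G$ be the normal subgroup acting diagonally on $V_1$, and put $L=K\cap G_1$. A point of $(V_1\setminus0)\times V'$ with $s=0$ lies in $U_L$. A point with $s\ne0$ can be moved into $U_L$ by the diagonal torus of $V_1$, which commutes with $L$. By Lemma 2.1, the part $N$ of $M_L$ over $(V_1\setminus0)\times V'$ is a projective crepant resolution. This torus acts on it.

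Put
$$\widetilde{\mathcal Y}_1=[N\times\mathbb A^1/\Gamma(G_1,L)].$$
Define $\widetilde{\mathcal Y}'_1$ in the same way from the second model, and define $\widetilde X_1$ by replacing $G$ with $G_1$ in $\widetilde X$.

Work over the affine chart $B_j=\{x_j\ne0\}$ of $\widetilde X_1$. Apply Proposition 3.1 first to the dilation of $x_{j+1}$ and then to the dilation of $x_{j+2}$. Each time we adjoin a factor $\mathbb G_m$ to the group, take $\chi$ to be the projection to it, and have $a=1$. The result is a $B_j$-linear equivalence
$$D(\widetilde{\mathcal Y}_1|_{B_j})\simeq D\big([N_{s\ne0}\times\mathbb A^3/(\Gamma(G_1,L)\times\mathbb G_m^2)]\big).$$

The group $L/K'$ acts freely on $\mathbb G_m^3\subset V_1$, and Lemma 2.1 gives $N_{s\ne0}=(\mathbb G_m^3\times M')/(L/K')$. The stack on the right is therefore
$$[\mathbb G_m^3\times M'\times\mathbb A^3/(\Gamma(G_1,K')\times\mathbb G_m^2)],$$
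which depends only on the slice. Composing with the inverse of the corresponding equivalence for the second model, we obtain a normalized equivalence
$$\Phi_j:D(\widetilde{\mathcal Y}_1|_{B_j})\longrightarrow D(\widetilde{\mathcal Y}'_1|_{B_j}).$$
It is the identity over $\{s\ne0\}$.

**Step 4. Gluing and descent.**

Over $B_j\cap B_{j+1}$, the wall-crossings for $x_j$ and $x_{j+1}$ are identities by Proposition 3.1(1). By Proposition 3.1(2), both $\Phi_j$ and $\Phi_{j+1}$ restrict there to the wall-crossing for $x_{j+2}$ on the first model, followed by the inverse wall-crossing on the second. Lemma 3.2 glues the $\Phi_j$ to a normalized equivalence $\Phi$ over $\widetilde X_1$.

Every element of $G$ preserves the cyclic order of the coordinates. It therefore carries the construction on one chart to the construction on its image. Hence $\Phi$ is $G/G_1$-invariant.

Let $U\subset\widetilde X$ be the open set lying over the points of $\mathbb P(V_1)$ whose stabilizer is contained in $G_1$. It contains $\{s=0\}$. Over $U$, the map $\widetilde X_1\to\widetilde X$ is a $G/G_1$-torsor, and (2.1) gives
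$$\widetilde{\mathcal Y}=[N\times\mathbb A^1/\Gamma(G,L)].$$
Thus $\widetilde{\mathcal Y}_1$ is the pull-back of $\widetilde{\mathcal Y}$ along this torsor, and similarly for the second model.

By Lemma 3.2, $\Phi$ descends to $U$ and then glues with the identity over $\{s\ne0\}$. These two open sets cover $\widetilde X$, so $D(\widetilde{\mathcal Y})\simeq D(\widetilde{\mathcal Y}')$. ∎

*Proof of Theorem 1.4.* Take slices successively along $V_1,\dots,V_k$, applying Proposition 4.1 or Proposition 5.1 at each stage. The last model has group $K_W$. By Corollary 2.2, its resolution has the form $V_1\times\dots\times V_k\times M_W$. ∎

## 6. Groups generated by junior elements

In this section, $G$ has an abelian normal subgroup of odd index. Its Sylow 2-subgroup is then abelian and normal. The group is solvable by the Feit–Thompson theorem, and its irreducible representations have odd dimension by Itô's theorem.

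The following lemma implies Proposition 1.2.

**Lemma 6.1.** *Suppose that $G$ is generated by junior elements, and let $W\subset V$ be an irreducible summand of dimension $d>1$. Then $W$ is trihedral. Moreover, some element of order three in $G$ permutes its coordinate lines nontrivially and acts trivially on all other summands.*

*Proof.* The image $\bar G\subset GL(W)$ is generated by elements of age at most one.

Suppose first that $W$ is primitive. Every abelian normal subgroup of $\bar G$ then lies in its scalar subgroup $Z$, so $\bar G/Z$ has odd order. Let $S=F/Z$ be a minimal normal subgroup of $\bar G/Z$. It is an elementary abelian $p$-group with $p$ odd. The centre of $F$ is $Z$, so commutators define a symplectic form on $S$. Write $|S|=p^{2m}$. The restriction $W|_F$ is a multiple of an irreducible representation $W_0$ of dimension $p^m$.

The image $\Pi\subset Sp(S)$ of $\bar G$ is irreducible and has odd order. It contains no transvection. Indeed, two non-commuting transvections generate $SL_2(\mathbb F_p)$, which has even order. If all its transvections commuted, they would generate a normal $p$-subgroup, which is trivial by irreducibility.

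Choose $g\in\bar G$ of age at most one with nontrivial image in $\Pi$. Then $|S^g|\le p^{2m-2}$. Write $W=W_0\otimes W_1$ and $g=g_0\otimes g_1$ with unitary factors. Conjugation by $g_0$ permutes, up to scalars of modulus one, a basis of $\operatorname{End}W_0$ indexed by $S$. Hence $|\operatorname{tr}g_0|^2\le|S^g|$, and so
$$|\operatorname{tr}g|\le d/p.$$
Since $1-\cos2\pi a\le5a$ for $a\ge0$, we obtain
$$d(1-1/p)\le d-\operatorname{Re}\operatorname{tr}g\le5.$$
As $d$ is an odd multiple of $p^m$, this forces $d=p\in\{3,5\}$.

The group $SL_2(\mathbb F_3)$ has no non-unipotent element of odd order, and those of $SL_2(\mathbb F_5)$ have order three. Thus $p=5$ and $g^3$ acts trivially on $S$. An automorphism of $F$ which is trivial on $Z$ and on $S$ is inner, so $g^3\in\mathbb C^\times F$. Its class in $S$ is fixed by $g$ and hence vanishes. Therefore $g^3$ is scalar. The bound $|\operatorname{tr}g|\le1$ now forces the eigenvalue multiplicities to be $2,2,1$ in some order. Then $g$ has age at least $4/3$, a contradiction.

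It follows that $\bar G$ permutes transitively the terms of a decomposition $W=W_1\oplus\dots\oplus W_l$ with $l>1$ odd. The orbits of the normal Sylow 2-subgroup on these terms have equal size, so they are trivial. The induced permutation group therefore has odd order.

A cycle of length $k$ contributes at least $(k-1)\dim W_1/2$ to the age. So $\dim W_1=1$, and a junior element inducing a nontrivial permutation induces a single 3-cycle. Such an element has eigenvalues $1,\omega,\omega^2$ on that cycle and is trivial elsewhere in $V$. Two 3-cycles with distinct overlapping supports generate a group of even order, so transitivity gives $l=3$. ∎

Now suppose that $V/G$ has a projective crepant resolution. For each three-dimensional irreducible summand $V_i$, choose an element $c_i$ as in Lemma 6.1. Let $A\subset G$ be the subgroup acting diagonally on all summands. Then
$$G=A\rtimes\prod_i\langle c_i\rangle.$$
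Let $A_i$ be the image of $A$ in $GL(V_i)$, and let $H_i\subset G$ be the subgroup acting trivially on all summands other than $V_i$.

**Lemma 6.2.** *If $V_i$ is not centred, then $|A_i|$ is prime to three, and $G$ acts on $V_i$ through $\mathbb C^\times H_i$.*

*Proof.* Suppose that three divides $|A_i|$. Then $c_i$ centralizes an element of order three in $A_i$. That element is scalar, so some $a\in A$ acts on $V_i$ as $\omega$.

The element $c_ia$ fixes a vector $v\in V_i$ with all coordinates nonzero. The image of $G_v$ in $GL(V_i)$ contains no nontrivial diagonal matrix, so it is generated by $\omega c_i$. By Corollary 2.2, some junior element of $G_v$ acts on $V_i$ as $(\omega c_i)^{\pm1}$. Its age on $V_i$ is already one, so it equals $(z_ic_i)^{\pm1}$. This gives $z_i\in G$, a contradiction.

By coprimality, $A_i=A_i^{c_i}\times[A_i,c_i]$. The first factor consists of scalars, and the second is the image of $[A,c_i]\subset H_i$. ∎

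## 7. Proofs of Theorem 1.1 and Theorem 1.3

Let $V_1,\dots,V_r$ be the three-dimensional irreducible summands which are not centred. By Lemma 6.2, $G$ acts on each of $H_1,\dots,H_r$ by inner automorphisms, so all their stability parameters are $G$-invariant. By [Y2], Lemma 4.2 therefore applies to every projective crepant resolution of $V_i/H_i$ for $i\le r$.

*Proof of Theorem 1.3.* For (1), apply Theorem 1.4 with $K=G$, $M=Y$ and $W=V_1\oplus\dots\oplus V_r$. We have
$$K_W=A_W\rtimes C,\qquad A_W=A\cap K_W,\qquad C=\langle c_1,\dots,c_r\rangle.$$
The order of $A_W$ is prime to three, so $A_W=A_W^C\times[A_W,C]$. Here $A_W^C=Z_0$ and $[A_W,C]\subset H_1\times\dots\times H_r$. Thus
$$K_W=Z_0\cdot(H_1\times\dots\times H_r).\tag{7.1}$$
If $Z_0=1$, Corollary 2.2(2) shows that $M_W$ is a product of projective crepant resolutions of the $V_i/H_i$. Applying Lemma 4.2 to the factors in turn gives $D(Y)\simeq D([V/G])$.

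For (2), the group $E$ commutes with $G$, so it acts on $Y$ by Section 2. Lemma 6.2 gives $E\cap G=1$. For the group $G\times E$, every three-dimensional irreducible summand except $V_1$ is centred. Apply Theorem 1.4 to this group, with model $(G,Y)$ and $W=V_1$ (or $W=0$ if $r=0$). One application of Lemma 4.2 finishes the proof. ∎

*Proof of Theorem 1.1.* We check that $Z_0=1$ in each case.

In case (a), suppose that $V_i$ is not centred. The image of $G$ on $V_i$ is $A_i\rtimes\langle c_i\rangle$, with $|A_i|$ prime to three. Nilpotence makes this product direct, hence abelian, which contradicts irreducibility. So $r=0$.

In case (b), the order of $Z_0$ is prime to three by Lemma 6.2.

In case (c), we have $r\le1$. If $r=1$, an element of $Z_0$ is a scalar of determinant one on $V_1$, so it lies in $\langle z_1\rangle\cap G=1$. ∎

**Example 7.1.** Let $H\subset SL_3(\mathbb C)$ be the Heisenberg group of order 27. For $k\geq 2$ and odd $m\ge3$, let $G\subset SL_{3k}(\mathbb C)$ be generated by $H^k$ and the block scalars $(t_1,\dots,t_k)$ satisfying $t_i^{3m}=1$ and $\prod t_i^3=1$. This group is non-abelian and nilpotent of odd order. It preserves no line and no symplectic form.

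The surface $\mathbb P^2/H$ has only $A_2$-singularities. If $S$ is its minimal resolution, then $\operatorname{Tot}(K_S)^k$ is a crepant resolution of $\mathbb C^{3k}/H^k$. The group $G/H^k$ acts on the fibres as $\mu_m^k\cap SL_k(\mathbb C)$. The quotient of a fibre is the toric hypersurface $u_1\cdots u_k=u^m$, which has a projective toric crepant resolution [DHZ]. Resolving fibrewise gives a projective crepant resolution of $\mathbb C^{3k}/G$. Theorem 1.1 applies to this resolution and to all the other projective crepant resolutions.

**Remark 7.2.** By (7.1), the first groups of odd order not covered by Theorem 1.3(1) occur in dimension six. They have the form $H_1\times H_2\times\mu_m$, where the $H_i\subset SL_3(\mathbb C)$ are irreducible trihedral groups with trivial centre, $m>1$ is prime to six, and $\mu_m$ acts on the two summands by $(t,t^{-1})$. We do not know whether these quotients have projective crepant resolutions. If one does, Theorem 1.3(2) gives the correspondence after dividing by $\mu_3$.

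## References

- [BFK] M. Ballard, D. Favero, L. Katzarkov, *Variation of geometric invariant theory quotients and derived categories*, J. Reine Angew. Math. 746 (2019).
- [BFN] D. Ben-Zvi, J. Francis, D. Nadler, *Integral transforms and Drinfeld centers in derived algebraic geometry*, J. Amer. Math. Soc. 23 (2010).
- [BK] R. Bezrukavnikov, D. Kaledin, *McKay equivalence for symplectic resolutions of quotient singularities*, Proc. Steklov Inst. Math. 246 (2004).
- [BKR] T. Bridgeland, A. King, M. Reid, *The McKay correspondence as an equivalence of derived categories*, J. Amer. Math. Soc. 14 (2001).
- [Br] T. Bridgeland, *Flops and derived categories*, Invent. Math. 147 (2002).
- [CI] A. Craw, A. Ishii, *Flops of G-Hilb and equivalences of derived categories by variation of GIT quotient*, Duke Math. J. 124 (2004).
- [DHZ] D. Dais, M. Henk, G. Ziegler, *All abelian quotient c.i.-singularities admit projective crepant resolutions in all dimensions*, Adv. Math. 139 (1998).
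- [GT] R. Guralnick, P. H. Tiep, *A problem of Kollár and Larsen on finite linear groups and crepant resolutions*, arXiv:1009.2535.
- [HL] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).
- [IR] Y. Ito, M. Reid, *The McKay correspondence for finite subgroups of SL(3,C)*, in Higher-dimensional complex varieties, de Gruyter, 1996.
- [IU] A. Ishii, K. Ueda, *The special McKay correspondence and exceptional collections*, arXiv:1104.2381.
- [Ka] Y. Kawamata, *Derived categories of toric varieties III*, arXiv:1412.8040.
- [KV] M. Kapranov, E. Vasserot, *Kleinian singularities, derived categories and Hall algebras*, Math. Ann. 316 (2000).
- [Re] M. Reid, *La correspondance de McKay*, Astérisque 276 (2002).
- [Se] E. Segal, *Equivalences between GIT quotients of Landau–Ginzburg B-models*, Comm. Math. Phys. 304 (2011).
- [Y1] R. Yamagishi, *On smoothness of minimal models of quotient singularities by finite subgroups of $SL_n(\mathbb C)$*, arXiv:1602.01572.
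- [Y2] R. Yamagishi, *Moduli of G-constellations and crepant resolutions II: the Craw–Ishii conjecture*, arXiv:2209.11901.
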